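\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{corc}{Corollary C}
\newtheorem*{ash}{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Ash's conjecture]{Isomorphisms between lattices of computably enumerable vector spaces modulo finite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove Ash's conjecture: every automorphism of the lattice of computably enumerable vector spaces modulo finite dimension is induced by a computable semilinear map with finite dimensional kernel and cokernel.
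This holds over every computable field, and also for isomorphisms between the lattices over two such fields.
Following Mori's treatment of projection lattices, we first pass from lattice isomorphisms to ring isomorphisms, here of the rings of computable operators modulo finite rank. We then determine all of these ring isomorphisms.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}
Metakides and Nerode \cite{MN} introduced the lattice of computably enumerable (c.e.) vector spaces in 1977, as a linear counterpart of the lattice of c.e.\ sets.
Let $F$ be a computable field, and let $V_F$ be the vector space over $F$ with a computable basis indexed by $\N=\{0,1,\ldots\}$. This is the space usually called $V_\infty$.
Its c.e.\ subspaces form a lattice $\cL(V_F)$ under intersection and sum.
Write $U=^*W$ if $(U+W)/(U\cap W)$ is finite dimensional, and let $\cL^*(V_F)$ be the quotient of $\cL(V_F)$ by this congruence.
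The purpose of this paper is to find all automorphisms of $\cL^*(V_F)$.

For sets, there are many automorphisms.
The lattice of c.e.\ sets modulo finite sets has $2^{\aleph_0}$ of them, and any maximal set can be carried to any other; see Soare \cite{So}.
Vector spaces behave differently, because the fundamental theorem of projective geometry applies to the atoms of $\cL(V_F)$.
Given a field isomorphism $\sigma\colon F\to K$, an additive map $S\colon V_F\to V_K$ is \emph{$\sigma$-semilinear} if $S(\lambda v)=\sigma(\lambda)Sv$ for all $\lambda\in F$ and $v\in V_F$.

\begin{theorem}[Guichard \cite{G}]\label{guichard}
Every automorphism of $\cL(V_F)$ is induced by a computable semilinear bijection of $V_F$.
\end{theorem}

The quotient $\cL^*(V_F)$ has no atoms, so no projective space is available in it.
It also has further automorphisms, such as the one induced by the shift of the basis.
Call a semilinear map \emph{Fredholm} if its kernel and cokernel are finite dimensional.
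The following conjecture goes back to the 1980s; see \cite{G, DHMM, DH2}.

\begin{ash}[Ash]
Every automorphism of $\cL^*(V_F)$ is induced by a computable semilinear Fredholm map.
\end{ash}

The closest earlier work that we know concerns special elements of $\cL^*(V_\Q)$.
Dimitrov, Harizanov, Miller and Mourad \cite{DHMM} proved that certain nonstandard fields, which arise from principal filters of this lattice, are rigid, and they drew consequences for automorphisms.
Dimitrov and Harizanov \cite{DH1} determined when two quasimaximal spaces with extendable bases lie in the same orbit, addressing a question of Downey and Remmel \cite{DR}.
We refer to \cite{DH2} for a survey.
To our knowledge the conjecture has remained open, as has the weaker assertion that there are only countably many automorphisms.

Our approach comes from operator algebras, where lattices without atoms are the rule.
Von Neumann \cite[Part II, Chapter IV]{N} showed that isomorphisms between the principal right ideal lattices of regular rings of order at least $3$ come from ring isomorphisms.
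Mori carried this method beyond complemented modular lattices.

\begin{theorem}[Mori {\cite[Theorems A and B]{Mo}}]
Let $M$ and $N$ be von Neumann algebras, where $M$ has no direct summand of type I$_1$ or I$_2$.
Every isomorphism between their projection lattices is induced by a unique ring isomorphism $LS(M)\to LS(N)$ of the algebras of locally measurable operators.
In types I$_\infty$ and III, every such ring isomorphism is a real $^*$-isomorphism followed by a similarity.
\end{theorem}

The idea is to find a ring in which the image of a $3$-frame can be straightened, to recover this ring from graphs, and then to study its isomorphisms separately.
Projection lattices may fail to be modular, whereas $\cL^*(V_F)$ fails to be complemented. The same plan works nevertheless.
Let $E(V_F)$ be the ring of computable linear operators on $V_F$, and let $R(V_F)$ be its quotient by the ideal of operators of finite rank.
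Each $T\in R(V_F)$ has a well-defined range $\ran T\in\cL^*(V_F)$.

\begin{thma}
Let $F$ and $K$ be computable fields.
For every lattice isomorphism $\Phi\colon\cL^*(V_F)\to\cL^*(V_K)$ there is exactly one ring isomorphism $\alpha\colon R(V_F)\to R(V_K)$ with $\Phi(\ran T)=\ran\alpha(T)$ for all $T\in R(V_F)$.
\end{thma}

Conversely, every ring isomorphism gives a lattice isomorphism (Proposition \ref{converse}).
The conjecture thus becomes a problem about a computable analogue of the Calkin algebra.
We say that a semilinear map $S\colon V_F\to V_K$ \emph{implements} $\alpha$ if $T'S-ST$ has finite dimensional range whenever $T\in E(V_F)$ and $T'\in E(V_K)$ represents the image of $T$ under $\alpha$.
The main work of the paper is the proof of the next theorem.

\begin{thmb}
Let $F$ and $K$ be computable fields.
Every ring isomorphism $\alpha\colon R(V_F)\to R(V_K)$ is implemented by a computable $\sigma$-semilinear Fredholm map, for some computable field isomorphism $\sigma\colon F\to K$.
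\end{thmb}

No effectivity is assumed of $\Phi$ or $\alpha$. Together the two theorems give the following.

\begin{corc}
Every lattice isomorphism $\cL^*(V_F)\to\cL^*(V_K)$ is induced by a computable semilinear Fredholm map.
In particular, Ash's conjecture is true over every computable field, and $\cL^*(V_F)$ has exactly $\aleph_0$ automorphisms.
\end{corc}

The difficulty in Theorem B is that $\alpha$ preserves each relation only up to an error of finite rank, and infinitely many such errors need not have a common bound.
We remove the errors by working with operators that almost commute with a shift of infinite multiplicity.
Such an operator has a symbol over a field of Laurent series, and symbols multiply exactly.
The required semilinear map turns out to be one coefficient of a Laurent series.

Section \ref{preliminaries} collects some computable linear algebra and constructs the symbols.
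Theorem A is proved in Section \ref{lattice}.
In Section \ref{ring} we prove Theorem B and describe the automorphism group.
Section \ref{questions} compares the result with other rigidity theorems for quotients and poses two questions.

\section{Preliminaries}\label{preliminaries}
We realize $V_F$ as the polynomial ring $F[z]$, with the monomials as basis, and we drop the index $F$ when one field is involved.
The letter $z$ also denotes the \emph{shift}, that is, multiplication by $z$.
The space of polynomials of degree less than $d$ is written $F[z]_{<d}$.

We write $U\leq^*W$ if $(U+W)/W$ is finite dimensional, and $[U]$ for the class of a c.e.\ subspace $U$ in $\cL^*(V)$.
For semilinear maps, $X\equiv Y$ means that $X-Y$ has finite dimensional range.
An operator and its class in $R(V)$ will often be denoted by the same letter.
The index $\ind X=\dim\ker X-\dim\operatorname{coker}X$ of Fredholm maps is additive under composition and invariant under $\equiv$.

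\subsection{Computable operators}
Linear dependence in $V$ is decidable. Hence every finite dimensional subspace is a decidable set.
A linear map defined on $V$ is computable precisely when its values on the monomials form a computable sequence.
Our algorithms may use finitely many fixed data, such as a basis of a given finite dimensional space.
All of this applies equally to other spaces with a computable basis, for instance to $V^3$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item The c.e.\ subspaces of $V$ are the ranges of the operators in $E(V)$. An infinite dimensional one is the range of an injective operator in $E(V)$.
\item For $X,Y\in E(V)$, we have $\ran X\leq^*\ran Y$ if and only if $X\equiv YZ$ for some $Z\in E(V)$.
\item An operator $X\in E(V)$ is invertible in $R(V)$ if and only if it is Fredholm.
\item If $U$ is an infinite dimensional c.e.\ subspace, there are $Y,L\in E(V)$ with $\ran Y\subset U$ and $LY=1$.
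\end{enumerate}
\end{lemma}
\begin{proof}
(1) Send $z^n$ to the $n$th vector in an enumeration of the subspace. For injectivity, first discard each vector that depends on its predecessors.

(2) Suppose that $\ran X\subset\ran Y+N$ with $\dim N<\infty$. For each $n$, search for $u_n$ with $Xz^n-Yu_n\in N$, and put $Zz^n=u_n$. The converse is clear.

(3) If $X$ is Fredholm, then (2) gives $Z$ with $XZ\equiv1$. Thus $X(ZX-1)\equiv0$, and $ZX\equiv1$ because $\ker X$ is finite dimensional. The converse is clear.

(4) Search for nonzero $u_0,u_1,\ldots\in U$ of strictly increasing degrees. The set $\Delta$ of these degrees is decidable. The $u_n$ and the $z^m$ with $m\notin\Delta$ together form a computable basis of $V$. Put $Yz^n=u_n$, $Lu_n=z^n$ and $Lz^m=0$ for $m\notin\Delta$.
\end{proof}

Let $S\colon V_F\to V_K$ be a computable $\sigma$-semilinear Fredholm map.
Then $\sigma$ is computable, since $S(\lambda v)=\sigma(\lambda)Sv$ and we can fix $v$ with $Sv\neq0$.
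So $S=J\tilde\sigma$, where $\tilde\sigma$ applies $\sigma$ to the coefficients and $J\in E(V_K)$ is Fredholm.
By Lemma \ref{basic}(3), $S$ implements exactly one ring isomorphism, namely
\begin{equation}\label{eq:implemented}
T\mapsto J(\tilde\sigma T\tilde\sigma^{-1})J^{-1}.
\end{equation}

\subsection{Almost invariant subspaces of the shift}
The subspace in the next lemma need not be c.e.

\begin{lemma}\label{degree}
Let $U\subset F[z]$ be a subspace with $zU\subset U+F[z]_{<d}$.
Then either $U\subset F[z]_{<d}$ or $U$ has finite codimension.
In particular, if $zU\leq^*U$, then $U=^*0$ or $U=^*F[z]$.
\end{lemma}
\begin{proof}
If $U$ contains a polynomial of degree $n\geq d$, the hypothesis shows that it contains one of degree $n+1$.
It then contains polynomials of all large degrees, and so has finite codimension.
\end{proof}

\subsection{Symbols}\label{symbols}
This subsection is an algebraic version of the symbol calculus of Toeplitz operators, in the spirit of Tate's treatment of residues \cite{T}.
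Let $W$ be $K$ or $V_K$, and let $W[y]$ be the space of polynomials in a variable $y$ with coefficients in $W$.
Put
\[
\Lambda:=K((y^{-1})),\qquad \widetilde W:=W\otimes_K\Lambda\supset W[y].
\]
The elements of $\widetilde W$ are the series $\sum_{k\leq m}w_ky^k$ whose coefficients $w_k\in W$ span a finite dimensional space.
The standard basis of $W$ is a basis of $\widetilde W$ over the field $\Lambda$.

Call a subset of $\widetilde W$ \emph{bounded} if it lies in $N\otimes y^dK[[y^{-1}]]$ for some finite dimensional $N\subset W$ and some $d\in\Z$.
The following facts are immediate.
Sums of two bounded sets are bounded, and so are images of bounded sets under $\Lambda$-linear maps.
A subspace of $W[y]$ is bounded if and only if it is finite dimensional.
The only bounded $K[y]$-submodule of $\widetilde W$ is $0$.

A \emph{computable} element of $\Lambda$ is given by an upper bound for its degree and a program for its coefficients. These elements form a field.
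A computable element of $\widetilde W$ is given as a finite combination of standard basis vectors with computable coefficients from $\Lambda$.

\begin{lemma}\label{symbol}
Let $X$ be a computable linear operator on $W[y]$ with $Xy\equiv yX$.
There is a unique $\Lambda$-linear operator $X^\sharp$ on $\widetilde W$ such that $(X^\sharp-X)(W[y])$ is bounded.
The map $X\mapsto X^\sharp$ is a unital homomorphism of $K$-algebras, and $X^\sharp=0$ if and only if $X\equiv0$.
Each $X^\sharp$ acts effectively on the computable elements of $\widetilde W$.
\end{lemma}
\begin{proof}
The operator $C:=Xy-yX$ has finite dimensional range. Hence, for $v\in W[y]$, the series
\begin{equation}\label{eq:symbol}
X^\sharp v:=Xv+\sum_{j\geq0}y^{-j-1}C(y^jv)
\end{equation}
defines an element of $\widetilde W$, and $X^\sharp v-Xv$ stays in a fixed bounded set.
We have
\[
X^\sharp(yv)=yXv+Cv+\sum_{j\geq1}y^{-j}C(y^jv)=yX^\sharp v.
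\]
So $X^\sharp$ is $K[y]$-linear on $W[y]$ and extends to a $\Lambda$-linear operator on $\widetilde W$.
The difference of two operators with the stated property maps $W[y]$ onto a bounded $K[y]$-submodule, so it vanishes.

Uniqueness shows that $X\mapsto X^\sharp$ is linear and unital.
It also gives multiplicativity, because
\[
X^\sharp Y^\sharp-XY=X^\sharp(Y^\sharp-Y)+(X^\sharp-X)Y
\]
has bounded image on $W[y]$.
Moreover, $X^\sharp=0$ means that $\ran X$ is bounded, that is, finite dimensional.

Finally, fix a basis of $\ran C$.
Formula \eqref{eq:symbol} then computes $X^\sharp w$ uniformly in the standard basis vector $w$.
Since sums and products of computable Laurent series are obtained effectively, the last assertion follows.
\end{proof}

Consider the case $W=K$, and write $z$ for $y$.
For a computable $f\in K((z^{-1}))$, let $T_fv$ be the polynomial part of $fv$.
Then $T_f\in E(V_K)$, $T_fz\equiv zT_f$, and $T_f^\sharp$ is multiplication by $f$.
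By Lemma \ref{symbol}, the map $f\mapsto T_f$ identifies the field of computable Laurent series with the commutant of $z$ in $R(V_K)$.
We write $f$ for the class of $T_f$.

Define $D_0,D_1\in E(V_K)$ by
\[
(D_0v)(z):=v(z^2),\qquad D_1:=zD_0.
\]
Splitting a polynomial into its even and odd parts gives $D_0^*,D_1^*\in E(V_K)$ with
\[
D_i^*D_j=\delta_{ij},\qquad D_0D_0^*+D_1D_1^*=1.
\]
Taking the polynomial part commutes with the substitution of $z^2$ for $z$, so
\begin{equation}\label{eq:dilation}
D_0f(z)=f(z^2)D_0
\end{equation}
for every computable Laurent series $f$. We use the same notation over $F$.

\begin{lemma}\label{center}
The center of $R(V_K)$ is $K$.
\end{lemma}
\begin{proof}
A central element commutes with $z$, so it is a Laurent series $f$.
By \eqref{eq:dilation}, $(f(z)-f(z^2))D_0=0$.
Nonzero series are invertible and $D_0\neq0$, so $f(z)=f(z^2)$.
A nonconstant series cannot satisfy this equation, as one sees from a nonzero exponent of least absolute value.
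\end{proof}

\section{Lattice isomorphisms of c.e.\ subspace lattices}\label{lattice}
The normalization and the graph identities below are taken from \cite[Section 3]{Mo}, which in turn follows \cite{N}.
See also \cite{St} for related results on lattices of submodules.
We start with the converse of Theorem A.
Note that $R(V)$ acts on $\cL^*(V)$ by $T[U]:=[TU]$.

\begin{proposition}\label{converse}
A ring isomorphism $\alpha\colon R(V_F)\to R(V_K)$ determines a lattice isomorphism $\Phi_\alpha\colon\cL^*(V_F)\to\cL^*(V_K)$ by $\Phi_\alpha(\ran T)=\ran\alpha(T)$.
It satisfies $\Phi_\alpha(Tu)=\alpha(T)\Phi_\alpha(u)$ for all $T\in R(V_F)$ and $u\in\cL^*(V_F)$.
If a computable semilinear Fredholm map $S$ implements $\alpha$, then $\Phi_\alpha([U])=[SU]$.
\end{proposition}
\begin{proof}
By Lemma \ref{basic}(1) and (2), the map $\ran T\mapsto T\cdot R(V)$ identifies $\cL^*(V)$ with the poset of principal right ideals of $R(V)$.
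This gives the first assertion, and the second follows from $T\ran X=\ran TX$.
For the third, let $U=\ran T$ and let $T'$ represent $\alpha(T)$. Then $SU=\ran ST=^*\ran T'S=^*\ran T'$.
\end{proof}

In particular, an invertible $J\in R(V)$ acts on $\cL^*(V)$ as the automorphism induced by conjugation by $J$.

Splitting the basis into three parts gives a computable isomorphism $V\cong V^3$. Hence
\[
R(V)\cong R(V^3)=\M_3(R(V)).
\]

\begin{lemma}\label{unique}
If $\Phi_\alpha=\Phi_\beta$, then $\alpha=\beta$.
\end{lemma}
\begin{proof}
The automorphism $\gamma:=\beta^{-1}\alpha$ of $R(V_F)$ fixes every principal right ideal.
Let $e$ be an idempotent. Applying this to $e$ and to $1-e$, we get $\gamma(e)e=e$ and $\gamma(e)(1-e)=0$. Thus $\gamma(e)=e$.
The ring $\M_3(R(V_F))$ is generated by idempotents: if $i\neq j$, then $re_{ij}=(e_{ii}+re_{ij})-e_{ii}$ and $re_{ii}=(re_{ij})e_{ji}$.
Hence $\gamma$ is the identity.
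\end{proof}

For the existence of $\alpha$ we work in $V^3$.
Let $\iota_i\colon V\to V^3$ and $\pi_i\colon V^3\to V$ be the coordinate maps, and put $a_i:=[\iota_iV]$.
For $i<j$ and $X\in E(V)$, define
\[
P_{ij}[X]:=[\{\iota_iv+\iota_jXv\mid v\in V\}]\in\cL^*(V^3).
\]

\begin{lemma}\label{graph}
The map $X\mapsto P_{ij}[X]$ induces a bijection from $R(V)$ onto the set of all $q\in\cL^*(V^3)$ with $q\wedge a_j=0$ and $q\vee a_j=a_i\vee a_j$.
An element $X\in R(V)$ is invertible if and only if $P_{ij}[X]\wedge a_i=0$ and $P_{ij}[X]\vee a_i=a_i\vee a_j$.
\end{lemma}
\begin{proof}
Every graph satisfies the two conditions on $q$.
The graphs of $X$ and $Y$ intersect in the graph of $X$ restricted to $\ker(X-Y)$. So they have the same class if and only if $X\equiv Y$.

Let $q=[Q]$ satisfy the two conditions.
After changing $Q$ by finite dimension, we may assume that $Q\subset\iota_iV+\iota_jV$ and $\pi_iQ=V$.
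For each $n$, search for $v_n$ with $\iota_iz^n+\iota_jv_n\in Q$, and put $Xz^n=v_n$.
Then $Q$ is the sum of the graph of $X$ and the finite dimensional space $Q\cap\iota_jV$. Thus $q=P_{ij}[X]$.

The last two conditions in the statement say that $X$ is Fredholm, so Lemma \ref{basic}(3) finishes the proof.
\end{proof}

The next proof is related to the theorem of Ash and Downey \cite{AD} that every c.e.\ subspace is a sum of two decidable ones.

\begin{lemma}\label{generate}
The lattice $\cL^*(V^3)$ is generated by $a_1,a_2,a_3$ and the elements $P_{12}[X]$, $P_{13}[X]$ with $X\in R(V)$.
\end{lemma}
\begin{proof}
Let $\cL_0$ be the sublattice that they generate.
First let $Y=(Y_1,Y_2,Y_3)\colon V\to V^3$ be a computable linear map with $LY_1=1$ for some $L\in E(V)$.
Its range consists of the vectors $(w,Y_2Lw,Y_3Lw)$ with $(1-Y_1L)w=0$. The class of this range is therefore
\[
(P_{12}[Y_2L]\vee a_3)\wedge(P_{13}[Y_3L]\vee a_2)\wedge\bigl((P_{12}[1-Y_1L]\wedge a_1)\vee a_2\vee a_3\bigr)\in\cL_0.
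\]

Next let $U\subset V^3$ be a c.e.\ subspace such that $\pi_1U$ is infinite dimensional.
Apply Lemma \ref{basic}(4) to $\pi_1U$ and search for preimages in $U$.
This gives a computable linear map $Y\colon V\to U$ and $L\in E(V)$ with $L\pi_1Y=1$.
Choose a computable linear map $X\colon V\to V^3$ with range $U$, and put $Z:=X-YL\pi_1X$.
Then $L\pi_1Z=0$, so $L\pi_1(Y+Z)=1$. Moreover,
\[
U=\ran Y+\ran Z=\ran Y+\ran(Y+Z).
\]
By the first paragraph, $[U]\in\cL_0$.

Finally, if $\pi_1U$ is finite dimensional, then $[U]\leq a_2\vee a_3$.
By modularity, $[U]=([U]\vee a_1)\wedge(a_2\vee a_3)$, and the preceding case applies to $[U]\vee a_1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Uniqueness is Lemma \ref{unique}.
For existence, regard $\Phi$ as an isomorphism $\cL^*(V_F^3)\to\cL^*(V_K^3)$.
We are free to compose it with the action of an invertible element of $R(V_K^3)$.

Write $\Phi(a_i)=[U_i]$, and choose injective computable linear maps $J_i\colon V_K\to V_K^3$ with range $U_i$.
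The spaces $U_1\cap U_2$ and $(U_1+U_2)\cap U_3$ are finite dimensional, and $U_1+U_2+U_3$ has finite codimension.
Hence $J(v_1,v_2,v_3):=\sum_iJ_iv_i$ is Fredholm.
Composing $\Phi$ with $J^{-1}$, we may assume that $\Phi(a_i)=a_i$ for $i=1,2,3$.
(This is the step for which \cite{Mo} needs LS-orthogonality. Here the inverse of $J$ is found by a search.)

By Lemma \ref{graph}, there are bijections $\beta_{ij}\colon R(V_F)\to R(V_K)$ that preserve invertibility and satisfy $\Phi(P_{ij}[X])=P_{ij}[\beta_{ij}(X)]$.
After composing $\Phi$ with $\operatorname{diag}(1,\beta_{12}(1)^{-1},\beta_{13}(1)^{-1})$, we may assume that $\beta_{12}(1)=\beta_{13}(1)=1$.

The sum of the graphs defining $P_{12}[Y]$ and $P_{23}[-X]$ consists of the vectors $(v,Yv+w,-Xw)$. Thus
\[
P_{13}[XY]=(P_{23}[-X]\vee P_{12}[Y])\wedge(a_1\vee a_3).
\]
Applying $\Phi$, we obtain $\beta_{13}(XY)=-\beta_{23}(-X)\beta_{12}(Y)$.
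The case $Y=1$ gives $-\beta_{23}(-X)=\beta_{13}(X)$, and then the case $X=1$ gives $\beta_{13}=\beta_{12}$.
So $\beta:=\beta_{12}=\beta_{13}$ is multiplicative.

The elements
\[
p:=(P_{12}[X]\vee a_3)\wedge(P_{13}[1]\vee a_2),\qquad q:=(P_{12}[Y]\vee P_{13}[1])\wedge(a_2\vee a_3)
\]
are the classes of $\{(v,Xv,v)\mid v\in V\}$ and $\{(0,-Yw,w)\mid w\in V\}$, respectively.
Hence $P_{12}[X+Y]=(p\vee q)\wedge(a_1\vee a_2)$. Applying $\Phi$ shows that $\beta$ is additive.

Let $\alpha\colon\M_3(R(V_F))\to\M_3(R(V_K))$ apply $\beta$ to each entry.
The element $P_{1j}[X]$ is the range of the matrix $e_{11}+Xe_{j1}$, and $a_i$ is the range of $e_{ii}$.
So $\Phi_\alpha$ and $\Phi$ agree on the generators in Lemma \ref{generate}, and therefore $\Phi=\Phi_\alpha$.
\end{proof}

\section{Ring isomorphisms of computable operators modulo finite rank}\label{ring}
Throughout this section, $\alpha\colon R(V_F)\to R(V_K)$ is a ring isomorphism.
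By Lemma \ref{center}, it restricts to a field isomorphism $\sigma\colon F\to K$, which is not yet known to be computable.

If $J\in E(V_K)$ is Fredholm and $S$ implements $J^{-1}\alpha(\cdot)J$, then $JS$ implements $\alpha$.
In proving Theorem B we may therefore compose $\alpha$ with inner automorphisms. This does not change $\sigma$.
We use this freedom to normalize $\alpha$ on two operators.

\begin{lemma}\label{shift}
There is an invertible $J\in R(V_K)$ with $J^{-1}\alpha(z)J=z$.
\end{lemma}
\begin{proof}
Let $Z\in E(V_K)$ represent $\alpha(z)$.
By Proposition \ref{converse} and Lemma \ref{degree}, we have:
\begin{itemize}
\item[$(*)$] Every $Z$-invariant c.e.\ subspace has finite dimension or finite codimension.
\end{itemize}
Suppose that the vectors $v,Zv,Z^2v,\ldots$ are linearly independent for some $v$.
Then $Jz^n:=Z^nv$ defines an injective computable operator with $ZJ=Jz$.
By $(*)$ it is Fredholm, and we are done.

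Assume that there is no such $v$.
Then every vector has a minimal polynomial with respect to $Z$, which can be computed from the vector.
Let $\cP$ be the nonempty set of monic irreducible polynomials that divide at least one of these minimal polynomials.

Suppose that $\cP$ is infinite.
Each member of $\cP$ is the minimal polynomial of some nonzero vector.
Using the Euclidean algorithm, we can therefore search successively for nonzero vectors $v_0,v_1,\ldots$ with pairwise coprime minimal polynomials.
The cyclic subspaces $K[Z]v_n$ are independent.
Hence $\sum_nK[Z]v_{2n}$ is an invariant c.e.\ subspace of infinite dimension and infinite codimension. This contradicts $(*)$.

So $\cP$ is finite. Let $q$ be the product of its members, and put $m:=\deg q\geq1$.
Every vector is annihilated by a power of $q(Z)$.
Choose a prime $\ell>m$ different from the characteristic of $K$.
The binomial coefficients $\binom{1/\ell}{j}$ belong to $\Z[1/\ell]$, so
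\[
B:=\sum_{j\geq0}\binom{1/\ell}{j}q(Z)^j
\]
makes sense. On each vector the sum is finite, and we can tell where it ends. Thus $B\in E(V_K)$, and $B^\ell=1+q(Z)$.

Let $q_0\in F[z]$ be obtained from $q$ by applying $\sigma^{-1}$ to the coefficients.
Then $b:=\alpha^{-1}(B)$ satisfies $b^\ell=1+q_0(z)$ in $R(V_F)$.
Multiplication by the polynomial $1+q_0$ is Fredholm of index $-m$.
So $b$ is invertible and $\ell\ind b=-m$. This is impossible, since $\ell>m\geq1$.
\end{proof}

\begin{lemma}\label{normal}
After composing $\alpha$ with an inner automorphism, we have
\[
\alpha(z)=z,\qquad\alpha(D_0)=cD_0,\qquad\alpha(D_1)=cD_1
\]
for some $c\in K\setminus\{0\}$.
\end{lemma}
\begin{proof}
By Lemma \ref{shift}, we may assume that $\alpha(z)=z$.
Since $D_0z=z^2D_0$, the element $a:=\alpha(D_0)$ satisfies $az=z^2a$.
Put $g:=aD_0^*+zaD_1^*$, so that $gD_0=a$ and $gD_1=za$. Then
\[
gzD_0=gD_1=za=zgD_0,\qquad gzD_1=gD_0z=az=z^2a=zgD_1.
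\]
As $D_0D_0^*+D_1D_1^*=1$, it follows that $gz=zg$.
By Subsection \ref{symbols}, $g$ is a computable Laurent series. It is nonzero because $a\neq0$.

Write $g=cz^mh(z)$ with $c\in K\setminus\{0\}$, $m\in\Z$ and $h\in1+z^{-1}K[[z^{-1}]]$. Put
\[
f(z):=z^{-m}\prod_{j\geq0}h(z^{2^j}).
\]
Each coefficient of the product depends only on an explicit finite number of factors.
So $f$ is a nonzero computable Laurent series, and $g(z)f(z^2)=cf(z)$.
By \eqref{eq:dilation},
\[
f^{-1}af=f^{-1}g(z)f(z^2)D_0=cD_0.
\]
Replace $\alpha$ by $f^{-1}\alpha(\cdot)f$. This still fixes $z$, and the formula for $D_1=zD_0$ follows.
\end{proof}

\begin{proof}[Proof of Theorem B]
Normalize $\alpha$ as in Lemma \ref{normal}.
Over either field, we have $D_1^kD_0z^n=z^{2^k(2n+1)-1}$, and every monomial occurs in this way exactly once.
Hence
\[
V[y]\to V,\qquad vy^k\mapsto D_1^kD_0v,
\]
is a computable linear bijection.
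Under it, multiplication by $y$ corresponds to $D_1$, and the inclusion of $V$ in $V[y]$ as the constant polynomials corresponds to $D_0$.
We use the notation of Subsection \ref{symbols} with $W=V_K$.\smallskip

\noindent\underline{Step 1}
We construct a representation of $E(V_F)$ on $\widetilde W$.

For $T\in E(V_F)$, let $\widehat T\in E(V_F)$ be the operator that corresponds to $vy^k\mapsto(Tv)y^k$.
The map $T\mapsto\widehat T$ is a unital homomorphism of $F$-algebras, and $\widehat T$ has infinite rank unless $T=0$. We have
\[
\widehat TD_1=D_1\widehat T,\qquad\widehat TD_0=D_0T.
\]
Applying $\alpha$ and cancelling $c$, we get
\begin{equation}\label{eq:amplify}
\alpha(\widehat T)D_1=D_1\alpha(\widehat T),\qquad\alpha(\widehat T)D_0=D_0\alpha(T).
\end{equation}
Let $X$ be a computable operator on $W[y]$ that represents $\alpha(\widehat T)$.
By the first equation, $Xy\equiv yX$. So we can define $\rho(T):=X^\sharp$.
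By Lemma \ref{symbol}, this does not depend on the choice of $X$, and $\rho$ is an injective unital ring homomorphism from $E(V_F)$ to the $\Lambda$-linear operators on $\widetilde W$.
It satisfies $\rho(\lambda T)=\sigma(\lambda)\rho(T)$ for $\lambda\in F$.

Let $T'\in E(V_K)$ represent $\alpha(T)$.
The second equation in \eqref{eq:amplify} says that the vectors $Xw-T'w$, $w\in W$, lie in a finite dimensional space.
Hence the vectors $\rho(T)w-T'w$, $w\in W$, form a bounded set.
By $\Lambda$-linearity, there is a finite dimensional subspace $N_T\subset W$, depending on $T$ and $T'$, such that
\begin{equation}\label{eq:error}
(\rho(T)-T'\otimes1)\widetilde W\subset N_T\otimes\Lambda.
\end{equation}

\noindent\underline{Step 2}
We construct semilinear maps $S_k$ that intertwine $T$ and $T'$ up to an error that does not depend on $k$.

We use operators of rank one, as in Eidelheit's classical argument \cite{E}.
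They vanish in $R(V_F)$, but $\rho$ does not annihilate them.
For $v\in V_F$, let $t_v\in E(V_F)$ be the operator $u\mapsto u(0)v$.
Since $\rho(t_1)\neq0$, there is a standard basis vector $\xi\in W$ with $\rho(t_1)\xi\neq0$. Define
\[
G\colon V_F\to\widetilde W,\qquad G(v):=\rho(t_v)\xi.
\]
This map is $\sigma$-semilinear. Since $Tt_v=t_{Tv}$, we have
\begin{equation}\label{eq:G}
G(Tv)=\rho(T)G(v),\qquad T\in E(V_F),\ v\in V_F.
\end{equation}
If $T_n$ is the operator with $T_nz^m=\delta_{mn}$, then $\rho(T_n)G(z^m)=\delta_{mn}G(1)$, and $G(1)\neq0$.
So the vectors $G(z^n)$, $n\in\N$, are linearly independent over $\Lambda$.

Expand $G(v)=\sum_{k\in\Z}S_k(v)y^k$. Each $S_k\colon V_F\to V_K$ is $\sigma$-semilinear.
Comparing coefficients in \eqref{eq:error} and \eqref{eq:G}, we obtain
\begin{equation}\label{eq:uniform}
\ran(S_kT-T'S_k)\subset N_T\qquad\text{for all }k\in\Z.
\end{equation}

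\noindent\underline{Step 3}
We show that some $S_k$ is Fredholm.

For $T=z$ we may take $T'=z$.
Choose $d$ with $N_z\subset K[z]_{<d}$. By \eqref{eq:uniform},
\[
z\ran S_k\subset\ran S_k+K[z]_{<d}\qquad\text{for all }k\in\Z.
\]
By Lemma \ref{degree}, each $\ran S_k$ lies in $K[z]_{<d}$ or has finite codimension.
If the first alternative held for every $k$, then $G(V_F)$ would lie in $K[z]_{<d}\otimes\Lambda$, which has dimension $d$ over $\Lambda$.
This contradicts the independence of the $G(z^n)$.
Fix $k$ such that $S:=S_k$ has range of finite codimension.

The map $Sz-zS$ vanishes on a subspace $U$ of finite codimension, and $z(U\cap\ker S)\subset\ker S$.
Thus $z\ker S\leq^*\ker S$.
Since $S$ has infinite rank, Lemma \ref{degree} shows that $\ker S$ is finite dimensional.
So $S$ is Fredholm, and by \eqref{eq:uniform} it implements $\alpha$.\smallskip

\noindent\underline{Step 4}
We show that $\sigma$ and $S$ are computable.

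By \eqref{eq:G}, we have $G(z^n)=\rho(z)^n\rho(t_1)\xi$.
This involves only two fixed symbols, and both act effectively by Lemma \ref{symbol}.
Hence $n\mapsto Sz^n$ is computable.

Take a computable sequence $(\lambda_n)$ in which every element of $F$ occurs infinitely often.
Define $T\in E(V_F)$ by $Tz^n=\lambda_nz^n$, and fix $T'$ and $N_T$ for this operator. By \eqref{eq:uniform},
\[
T'Sz^n-\sigma(\lambda_n)Sz^n\in N_T\qquad\text{for all }n.
\]
Given $\lambda\in F$, search for $n$ with $\lambda_n=\lambda$ and $Sz^n\notin N_T$.
Such an $n$ exists, because $N_T$ and $\ker S$ are finite dimensional.
Then $\sigma(\lambda)$ is the unique $\mu\in K$ with $T'Sz^n-\mu Sz^n\in N_T$, and we find it by another search.
Thus $\sigma$ is computable, and so is $S(\sum_n\mu_nz^n)=\sum_n\sigma(\mu_n)Sz^n$.
\end{proof}

The first assertion of Corollary C now follows from Theorems A and B and Proposition \ref{converse}.
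There are only countably many computable maps, so there are at most $\aleph_0$ automorphisms.
Part (3) of the next corollary shows that there are infinitely many.

\begin{corollary}
Let $F$ and $K$ be computable fields.
\begin{enumerate}
\item The lattices $\cL^*(V_F)$ and $\cL^*(V_K)$ are isomorphic if and only if $F$ and $K$ are computably isomorphic.
\item Two computable semilinear Fredholm maps $S_1,S_2\colon V_F\to V_K$ induce the same lattice isomorphism if and only if they belong to the same field isomorphism and $S_2\equiv\lambda S_1$ for some $\lambda\in K\setminus\{0\}$.
\item The index defines a homomorphism from the automorphism group of $\cL^*(V_F)$ onto $\Z$. Its kernel consists of the automorphisms that come from automorphisms of $\cL(V_F)$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) This follows from Theorems A and B and from \eqref{eq:implemented}.

(2) Sufficiency is clear.
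If $S_1$ and $S_2$ induce the same lattice isomorphism, then they implement the same ring isomorphism by Lemma \ref{unique}.
Its restriction to the center determines $\sigma$, so $S_i=J_i\tilde\sigma$ with a common $\sigma$.
By \eqref{eq:implemented}, $J_1^{-1}J_2$ is central in $R(V_K)$. It is therefore a nonzero scalar by Lemma \ref{center}.

(3) The homomorphism is well defined by (2), and it is onto because $\ind z=-1$.
Suppose that $S=J\tilde\sigma$ has index $0$.
Choose a computable projection onto $\ker J$, and compose it with an isomorphism from $\ker J$ onto a complement of $\ran J$.
Adding the result to $J$ gives a computable bijection $J_0\equiv J$, and $J_0\tilde\sigma$ induces an automorphism of $\cL(V_F)$.
Conversely, an automorphism that comes from $\cL(V_F)$ has index $0$ by Theorem \ref{guichard}.
\end{proof}

Corollary C also describes all orbits.
Two elements $[U]$ and $[W]$ of $\cL^*(V_F)$ are automorphic if and only if $SU=^*W$ for some computable semilinear Fredholm map $S$.

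\section{Questions}\label{questions}
Effectivity entered our proofs only in checking that the objects constructed were computable or c.e.
One may therefore drop it altogether: allow arbitrary fields, subspaces, operators and Laurent series, replace each search by a choice, and omit Step 4.
The same arguments then show, in ZFC, that for a vector space of dimension $\aleph_0$ every automorphism of the lattice of all subspaces modulo finite dimension is induced by a semilinear Fredholm map.

This resembles the theorem of Alperin, Covington and Macpherson \cite{ACM} on the symmetric group of $\N$ modulo finitary permutations, whose outer automorphism group is infinite cyclic.
The Calkin algebra behaves differently.
It has outer automorphisms under the continuum hypothesis \cite{PW}, and none under the open coloring axiom \cite{Fa}.

Lemma \ref{shift} uses the surjectivity of $\alpha$ in an essential way, so our method does not describe embeddings.
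Amplifications such as $T\mapsto T\oplus T$ show that the answer must involve multiplicities.

\begin{question}
What are the lattice embeddings of $\cL^*(V_F)$ into $\cL^*(V_K)$ that preserve the least and the greatest element?
\end{question}

In the proof of Theorem B, an isomorphism is recovered from its values on finitely many operators.
This suggests that the rigidity may be visible in first-order logic.

\begin{question}
Is $\cL^*(V_F)$ bi-interpretable, with finitely many parameters, with the standard model of arithmetic?
\end{question}

\end{document}
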